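\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\cstar}{\mbox{$C^*$}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

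\title[Nilpotent deformations and quantum nilmanifolds]{Deformation by nilpotent Lie groups and Morita equivalence for quantum nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every solution of the classical Yang--Baxter equation on a nilpotent Lie algebra is shown to give a strict deformation quantization of every \cstar-algebra on which the group acts. The deformed algebras, which include the quantum Heisenberg manifolds, are identified up to Morita equivalence. We also classify the Galois objects and the dual unitary 2-cocycles of every exponential Lie group: they correspond to the conjugacy classes of unimodular solutions of that equation.
\end{abstract}

\maketitle

{\bf Introduction.} The quantum Heisenberg manifolds $D^c_{\mu\nu}$ of \cite{rhm} and the non-commutative tori have a common origin. Both are obtained from a commutative \cstar-algebra with an action of $\RR^d$ by Rieffel's deformation formula (\cite{rmem}; see \cite{ae} and Remark \ref{qhm}). Abadie determined in \cite{ab} the Morita equivalence classes of the algebras $D^c_{\mu\nu}$. Her equivalences come from a twisted form of Green's theorem on commuting proper actions.

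Rieffel's formula is universal: it applies to every action of $\RR^d$ on every \cstar-algebra. However, it only reaches Poisson brackets built from commuting vector fields, and this leaves out all symplectic nilmanifolds other than tori. Rieffel asked in \cite[Question 3]{rq} for universal deformation formulas, at the analytical level, for other Lie groups. For formal power series the answer is due to Drinfeld (\cite{dr}): there is such a formula for each solution $r\in\Lambda^2\g$ of the classical Yang--Baxter equation. Etingof and Gelaki (\cite{eg}) showed that, for unipotent algebraic groups, these solutions classify the Hopf 2-cocycles.

The analytical results known to us concern special families of groups. Bieliavsky and Gayral (\cite{bg}) obtained a universal formula for the negatively curved K\"ahlerian Lie groups, none of which is unimodular. The analogues of Hopf 2-cocycles for a locally compact group are its dual unitary 2-cocycles and, more generally, its Galois objects (\cite{dc}). Neshveyev and Tuset (\cite{nt}) deform \cstar-algebras by a given dual cocycle and, for regular cocycles, relate the result to a twisted crossed product. Cocycles were constructed in \cite{bgnt1} and \cite{bgnt2} for groups with an abelian normal subgroup that plays the role of a Lagrangian; not every symplectic nilpotent group has one (\cite{bc}). Convergence of formal twists on analytic vectors is studied in \cite{ehw}.

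Here we solve both the existence and the classification problem for all nilpotent Lie groups. For each solution $r$ on a nilpotent Lie algebra, and each action of the group on a \cstar-algebra $A$, we construct a strict deformation quantization $\{A_\hbar\}$ on the whole algebra of smooth vectors, and we show that $A_\hbar$ is stably isomorphic to a twisted crossed product of $A$ (Theorem \ref{udf}). This quantizes every left-invariant Poisson structure on every nilmanifold, and yields a Morita equivalence of Green's type for the resulting algebras (Theorem \ref{green}). We then show that a nilpotent group has no Galois objects besides those produced by this construction. In fact we classify the Galois objects and dual unitary 2-cocycles of all exponential Lie groups (Theorem \ref{main}). They correspond to the conjugacy classes of those solutions $r$ whose support is unimodular. For the Heisenberg group this recovers exactly the two parameters $\mu$ and $\nu$. We do not obtain a strict deformation quantization when the support of $r$ is not nilpotent.

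The product we use is Drinfeld's, in the form given by the Weyl correspondence on a flat coadjoint orbit (\cite{ped}; compare \cite{rlie}). It is recalled in Section 1. For scalar symbols and a fixed value of $\hbar$, a boundedness theorem for this correspondence was proved in \cite{bb}. Section 2 extends the product to \cstar-algebras and treats the classical limit, by means of a decay estimate that is uniform as the group is contracted to a vector group. Quantum nilmanifolds are the subject of Section 3. The classification is carried out in Section 4, by combining Mackey's normal subgroup analysis with Takesaki duality.

\section{The Weyl correspondence for unimodular symplectic Lie groups.}

The letters $G$, $H$, $L$ stand for connected, simply connected Lie groups. Such a group is exponential if its exponential map is a diffeomorphism. Exponential groups are solvable. They include the nilpotent groups, and the class is closed under passing to connected subgroups and to central extensions by $\RR$. We identify an exponential group $H$ with its Lie algebra $\h$, write $xy$ for the group product, and set $(\lambda_w\phi)(x)=\phi(w^{-1}x)$.

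\begin{nota}
The support of $r\in\Lambda^2\g$ is the smallest subspace $\h\subset\g$ such that $r\in\Lambda^2\h$. Write $r=\frac12\sum r^{jk}X_j\wedge X_k$ in a basis of $\h$, and let $\omega$ be the form on $\h$ whose matrix is the inverse of $(r^{jk})$. Then $r$ solves the classical Yang--Baxter equation if and only if $\h$ is a subalgebra and $\omega$ is a 2-cocycle (\cite{dr}). In that case we call $r$ an {\em $r$-matrix}. We say that it is {\em unimodular} if $\h$ is unimodular.
\end{nota}

Let $H$ be exponential, and let $\omega$ be any real 2-cocycle on $\h$. Let $\tilde\h=\h\oplus\RR Z$ be the central extension with bracket $[X,Y]+\omega(X,Y)Z$. In the corresponding group $\tilde H$ we have
\[\exp(x)\exp(y)=\exp\big(xy+P(x,y)Z\big),\qquad x,y\in\h,\]
for a smooth function $P$ with $P(x,-x)=0$. Thus $\sigma=e^{iP}$ is a multiplier on $H$. Every Borel multiplier on $H$ is cohomologous to one of this form, and its class determines $\omega$ up to a coboundary. The operators
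\[(U_wF)(x)=\sigma(w,w^{-1}x)F(w^{-1}x)\]
on $L^2(H)$ satisfy $U_xU_y=\sigma(x,y)U_{xy}$. They generate the twisted group von Neumann algebra $W^*(H,\sigma)$.

We identify $\h^*$ with the hyperplane $\{\xi\in\tilde\h^*:\xi(Z)=1\}$. The coadjoint action of $\tilde H$ then gives an affine action $(w,\xi)\mapsto w\cdot\xi$ of $H$ on $\h^*$. Set $\omega_\xi(X,Y)=\omega(X,Y)+\xi([X,Y])$ and $\Delta(\xi)=\det\omega_\xi$. The orbit map at $\xi$ has differential $X\mapsto-\omega_\xi(X,\cdot)$, so the open orbits are the connected components of $\{\Delta\neq0\}$. Also,
\begin{equation}\label{equiv}
\omega_{w\cdot\xi}=\omega_\xi(\Ad_w^{-1}\cdot,\Ad_w^{-1}\cdot),\qquad \Delta(w\cdot\xi)=(\det\Ad_w)^{-2}\Delta(\xi).
\end{equation}
The equivalence of (1) and (2) below goes back to \cite{lm}.

\begin{prop}\label{flat}
The following conditions are equivalent.
\begin{enumerate}
\item $\omega$ is non-degenerate and $H$ is unimodular.
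\item $H$ acts simply transitively on $\h^*$.
\item $H$ has a conull orbit in $\h^*$.
\item $W^*(H,\sigma)$ is a factor.
\end{enumerate}
When they hold, $H$ has a unique irreducible $\sigma$-representation $(\pi,\cH)$, and $U_w\mapsto\pi(w)$ extends to an isomorphism $W^*(H,\sigma)\cong B(\cH)$.
\end{prop}

\begin{proof}
Assume (1). By (\ref{equiv}), the polynomial $\Delta$ is constant on the open orbit of $0$, so it is a non-zero constant. Hence all orbits are open and the action is transitive. The orbit map $H\to\h^*$ is a covering, and therefore a diffeomorphism. This gives (2), and (2) implies (3).

Assume (3). The conull orbit $O$ is open, so $O=\{\Delta\neq0\}$. Its stabilizers are discrete. They are also connected, as are all coadjoint stabilizers in an exponential group (\cite{ber}). Thus $O\cong H$ is contractible. A non-empty real algebraic set has a non-zero fundamental class in Borel--Moore homology with coefficients in $\ZZ/2$ (\cite{bh}). By Alexander duality, its complement in a Euclidean space is not contractible. It follows that $\Delta$ has no zeros. In particular, $\omega$ is non-degenerate.

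Now let $X\in\h$, and let $T$ be the endomorphism of $\tilde\h^*$ given by its coadjoint action. Extend $\Delta$ to a homogeneous polynomial on $\tilde\h^*$. By (\ref{equiv}), it is an eigenvector of the linear vector field $T$, with eigenvalue $-2\Tr\ad X$. It is then an eigenvector of the semisimple part $T_s$ of $T$, with the same eigenvalue. The image of $T_s$ lies in that of $T$, hence in $Z^\perp$, so $\ker T_s$ contains a point $\xi$ with $\xi(Z)=1$. Evaluating at $\xi$ gives $(\Tr\ad X)\Delta(\xi)=0$. This proves (1).

Finally, $\tilde H$ is of type I, and its irreducible representations are in bijection with its coadjoint orbits (\cite{ber}). Those in which $\exp tZ$ acts as $e^{it}$ correspond to the $H$-orbits in $\h^*$. The representation $U$ is induced from this character of $\exp\RR Z$. By \cite{fu}, the measure class in its central decomposition is the image of the Lebesgue class on $\h^*$ under the orbit correspondence. So (3) is equivalent to (4), and the last assertion follows from (2).
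\end{proof}

Suppose that these conditions hold. Let $j(y)\,dy$ be the Haar measure of $H$, and define
\[\theta(x)=x\cdot0,\qquad (\cW F)(x)=\int_\h F(y)j(y)^{1/2}e^{i\langle\theta(x),y\rangle}\,dy,\]
\[\Op(\cW F)=\int_\h F(y)\pi(y)j(y)\,dy .\]

\begin{prop}\label{weyl}
The map $\Op$ extends to a multiple of a unitary from $L^2(H)$ onto the Hilbert--Schmidt operators on $\cH$, and
\[\Op(\lambda_w\phi)=\pi(w)\Op(\phi)\pi(w)^*.\]
\end{prop}

\begin{proof}
The diffeomorphism $\theta$ is equivariant, so it carries Haar measure to a multiple of Lebesgue measure. By the Plancherel theorem on $\h$, $\cW$ is a multiple of a unitary. Since $H$ is unimodular, $W^*(H,\sigma)$ has a canonical trace whose Hilbert space is $L^2(H)$. This trace is a multiple of the trace of $B(\cH)$, which proves the first assertion.

Write the adjoint action of $w$ on $y\in\h\subset\tilde\h$ as $\Ad_wy+c(w,y)Z$. Then $\pi(w)\pi(y)\pi(w)^*=e^{ic(w,y)}\pi(\Ad_wy)$, and
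\[c(w,y)+\langle\theta(x),\Ad_wy\rangle=\langle\theta(w^{-1}x),y\rangle .\]
As $\Ad_w$ preserves both $j$ and $dy$, the second assertion follows.
\end{proof}

\begin{rk}\label{nil}
Let $H$ be nilpotent and $\omega$ non-degenerate. Then $j=1$, and $P$ and $\theta$ are polynomial. The proof that (1) implies (2) applies to the complexified group. So the complexification of $\theta$ is a bijective polynomial map, and hence $\theta^{-1}$ is polynomial. In particular, $\cW$ is an automorphism of the Schwartz space $\cS=\cS(\h)$.

We shall use the following theorem of Howe and Pedersen (\cite{how}, \cite{ped}). Let $\cH_\infty$ be the space of smooth vectors of $\pi$. Then $\Op$ is a topological isomorphism of $\cS$ onto $\cH_\infty\hat\otimes\overline{\cH}_\infty$, and $(\cW^{-1}\phi)(w)$ is a fixed multiple of $\Tr(\pi(w)^*\Op(\phi))$. Consequently the rank-one operators $|\xi\rangle\langle\eta|$, for $\xi,\eta\in\cH_\infty$, span a dense subspace of $\Op(\cS)$, and the functions $w\mapsto\Tr(\pi(w)^*|\xi\rangle\langle\eta|)$ span a dense subspace of $\cS$.
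\end{rk}

\section{Deformation of \cstar-algebras by actions of nilpotent Lie groups.}

In this section $r\neq0$ is an $r$-matrix whose support $\h$ is nilpotent. We fix a Euclidean norm on $\h$.

\begin{nota}
For $\eps\in\RR$, let $H_\eps$ be the group of the Lie algebra $(\h,\eps[\cdot,\cdot])$. The form $\omega$ is a non-degenerate 2-cocycle for each of these brackets. The objects of Section 1 associated with $(H_\eps,\omega)$ carry the index $\eps$, which we omit when it is fixed. {\em All estimates below are uniform for $\eps$ in a bounded set.}

We write $\check\phi=\cW^{-1}\phi$ and define, for $\phi,\psi\in\cS$,
\[\phi\star_\eps\psi=\cW(\check\phi*\check\psi),\qquad\mbox{where } F*F'=\int F(w)U_wF'\,dw .\]
We also write $U_w\star\phi=\cW(U_w\check\phi)$.
\end{nota}

For $\hbar=\eps^2>0$, the map $x\mapsto\eps x$ is an isomorphism from $H_\eps$ onto $H=H_1$. It carries $\omega$ to $\omega/\hbar$, and $\sigma_\eps$ to the multiplier $\sigma^\hbar=e^{iP/\hbar}$. The group $H_0$ is the vector group $\h$. There $\cW$ takes the point mass at $y$ to $e_y(x)=e^{i\omega(y,x)}$, and $\star_0$ is the Moyal product, determined by $e_y\star_0e_z=e^{i\omega(y,z)/2}e_{y+z}$. For the coordinate functions this gives
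\begin{equation}\label{moyal}
(x_j\star_0x_k)(0)=\tfrac i2r^{jk}.
\end{equation}

The product $\star_\eps$ is associative, each $\lambda_w$ is an automorphism of it, and $\overline{\phi\star\psi}=\bar\psi\star\bar\phi$. Since $(F*F')(0)=\int F(y)F'(-y)\,dy$, Fourier inversion gives
\begin{equation}\label{trace}
\int\phi\star\psi=\int\phi\,\psi .
\end{equation}

The group law of $H_\eps$ and the function $P_\eps$ are polynomial in all variables, including $\eps$. So are $\theta_\eps(x)=\eps^{-1}\theta_1(\eps x)$ and $\theta_\eps^{-1}(\xi)=\eps^{-1}\theta_1^{-1}(\eps\xi)$. Thus the operations $\star_\eps$, $\lambda_w$ and $U_w\star\cdot$ are composed of Fourier transforms, polynomial changes of variables with polynomial inverses, multiplications by unimodular functions with polynomial phase, and integrations. It follows that they are continuous on $\cS$ and smooth in $\eps$. Their continuity estimates, and those of their $\eps$-derivatives, grow at most polynomially in $w$. We fix $s\geq1$ such that
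\begin{equation}\label{peetre}
1+|xy|\leq C(1+|x|)^s(1+|y|)^s .
\end{equation}

All these operations make sense for functions with values in a Banach algebra $E$, or in a Banach module over $E$.

\begin{prop}\label{decay}
For each continuous seminorm $p$ on $\cS(\h,E)$ and each $N$, there is a continuous seminorm $q$ such that
\[p(\phi\star\lambda_w\psi)+p(\lambda_w\phi\star\psi)\leq(1+|w|)^{-N}q(\phi)q(\psi).\]
\end{prop}

\begin{proof}
By expanding $\phi$ and $\psi$ in Hermite functions we may assume that $E=\CC$. By complex conjugation it suffices to estimate the first term. From (\ref{trace}) we get
\[\|\phi\star\lambda_w\psi\|_{L^2}^2=\int(\bar\phi\star\phi)(x)\,(\psi\star\bar\psi)(w^{-1}x)\,dx .\]
Both factors are Schwartz functions, and $w=x(w^{-1}x)^{-1}$. By (\ref{peetre}), the integral decreases faster than any power of $|w|$, uniformly on bounded sets of $\cS$.

The topology of $\cS$ is given by the norms $\|\phi\|_{(k)}=\|\mathcal N^k\phi\|_{L^2}$, where $\mathcal N$ is the harmonic oscillator, and $\|\phi\|_{(k)}^2\leq\|\phi\|_{L^2}\|\phi\|_{(2k)}$. Since $\|\phi\star\lambda_w\psi\|_{(2k)}$ grows at most polynomially in $w$, the norm $\|\phi\star\lambda_w\psi\|_{(k)}$ decreases rapidly. Each of these bounds involves finitely many seminorms of $\phi$ and $\psi$.
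\end{proof}

\begin{defi}
Let $\cB^m_\eps(E)$ be the Fr\'echet space of smooth functions $f:\h\to E$ such that $(1+|x|)^{-m}\|Df(x)\|$ is bounded for every left-invariant differential operator $D$ on $H_\eps$. Let $\cB_\eps(E)=\bigcup_m\cB^m_\eps(E)$. A sequence {\em converges boundedly} if it is bounded in some $\cB^m_\eps(E)$ and converges in $C^\infty(\h,E)$.
\end{defi}

Fix $\chi\in C_c^\infty(\h)$ with $\int\chi=1$, and set $f_u(x)=\chi(x)f(ux)$. For $f\in\cB^m_\eps(E)$, every Schwartz seminorm of $f_u$ is $O((1+|u|)^{ms})$. Moreover $\lambda_uf_u=(\lambda_u\chi)f$, so
\[f=\int\lambda_uf_u\,du .\]
The integrals over $\{|u|\leq R\}$ are compactly supported functions, and they converge boundedly to $f$. If $f$ is a Schwartz function, they converge in $\cS(\h,E)$.

\begin{prop}\label{ext}
The formula
\begin{equation}\label{prod}
f\star g=\iint\lambda_uf_u\star\lambda_vg_v\,du\,dv
\end{equation}
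defines an associative product on $\cB_\eps(E)$. It is the unique extension of the product of $\cS(\h,E)$ that is continuous for bounded convergence. It commutes with $\lambda$, and it is the pointwise product if one factor is constant. If $\psi\in\cS(\h,E)$, then $f\star\psi=\int\lambda_uf_u\star\psi\,du$, the integral being convergent in $\cS(\h,E)$.
\end{prop}

\begin{proof}
The integrand equals $\lambda_u(f_u\star\lambda_{u^{-1}v}g_v)$. On a fixed compact set, each derivative of $\lambda_u\phi$ is $O(|u|^{-\infty})$, uniformly for $\phi$ in a bounded subset of $\cS(\h,E)$. By Proposition \ref{decay}, every $C^\infty$-seminorm of the integrand is therefore at most
\[C(1+|u|)^{-N}(1+|u^{-1}v|)^{-N}q(f_u)q(g_v),\]
where $N$ is arbitrary and $q$ depends on $N$. The order of growth of $q(f_u)q(g_v)$ does not depend on $q$. So, by (\ref{peetre}), the integrand decreases rapidly in $(u,v)$. Hence (\ref{prod}) is a continuous bilinear map from $\cB^m_\eps\times\cB^m_\eps$ to $C^\infty(\h,E)$, for every $m$. A change of variables shows that it commutes with $\lambda$.

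Let $f,g\in\cB^m_\eps$. The seminorms of $\lambda_x^{-1}f$ and $\lambda_x^{-1}g$ in $\cB^{ms}_\eps$ are $O((1+|x|)^{ms})$. Since
\[D(f\star g)(x)=D(\lambda_x^{-1}f\star\lambda_x^{-1}g)(0)\]
for left-invariant $D$, the product maps $\cB^m_\eps\times\cB^m_\eps$ continuously into $\cB^{2ms}_\eps$. Continuity for bounded convergence now follows by dominated convergence.

On Schwartz functions, (\ref{prod}) is the original product. Uniqueness and associativity follow, because compactly supported functions are dense for bounded convergence. The formula for $f\star\psi$ is obtained by integrating first in $v$, and it converges in $\cS(\h,E)$ by Proposition \ref{decay}.

Finally, for $\phi,\eta\in\cS$, (\ref{trace}) gives
\[\int\eta\,(\phi\star1)=\iint(\eta\star\phi)\,\lambda_v\chi\,dx\,dv=\int\eta\star\phi=\int\eta\,\phi .\]
So $\phi\star1=\phi$, and likewise $1\star\phi=\phi$. The statement about constants follows by linearity and density.
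\end{proof}

Let $A$ be a \cstar-algebra, represented faithfully on a Hilbert space $\cK$. For $f\in\cB^0_\eps(A)$ and $\xi\in\cS(\h,\cK)$ set $L_f\check\xi=(f\star\xi)\check{\ }$.

\begin{prop}\label{bdd}
The map $f\mapsto L_f$ extends to an injective map of $\cB^0_\eps(A)$ into the bounded operators on $L^2(\h,\cK)$, and $\|L_f\|$ is dominated by a continuous seminorm. Also $L_f^*=L_{f^*}$, and $L_fL_g=L_{f\star g}$ whenever $f\star g\in\cB^0_\eps(A)$.
\end{prop}

\begin{proof}
For a Schwartz function $\phi$ we have $L_\phi=\int\check\phi(y)\otimes U_y\,dy$. Hence $\|L_\phi\|\leq\|\check\phi\|_{L^1}$, $L_\phi^*=L_{\phi^*}$, and $L_{\lambda_u\phi}=U_uL_\phi U_u^*$. Let $T_u=L_{\lambda_uf_u}$. By Proposition \ref{decay},
\[\|T_u^*T_v\|+\|T_uT_v^*\|\leq(1+|u^{-1}v|)^{-N}p(f)^2\]
for a continuous seminorm $p$ on $\cB^0_\eps(A)$. For large $N$, the Cotlar--Stein lemma gives $\|\int T_u\,du\|\leq Cp(f)$, and this operator is $L_f$ by Proposition \ref{ext}. The algebraic identities follow from the same proposition. By (\ref{trace}) we have $\int f\star\xi=\int f\xi$, so $L_f=0$ implies $f=0$.
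\end{proof}

From now on $\alpha$ is a strongly continuous action of $H$ on $A$, and $A^\infty$ is the Fr\'echet algebra of its smooth vectors. The bracket defined by $r$ is
\[\{a,b\}=\sum r^{jk}(X_ja)(X_kb).\]
The group $H_\eps$ acts on $A$ by $\alpha^\eps_x=\alpha_{\eps x}$. For $a\in A^\infty$ set $a^\eps(x)=\alpha^\eps_x(a)$. The left-invariant vector field of $H_\eps$ given by $X\in\h$ takes $a^\eps$ to $\eps(Xa)^\eps$, so $a^\eps\in\cB^0_\eps(A)$.

\begin{defi}
For $\hbar=\eps^2\geq0$ and $a,b\in A^\infty$, set
\[a\times_\hbar b=(a^\eps\star_\eps b^\eps)(0),\qquad\|a\|_\hbar=\|L_{a^\eps}\| .\]
\end{defi}

The sign of $\eps$ is immaterial, because $x\mapsto-x$ is an isomorphism from $H_\eps$ onto $H_{-\eps}$ that preserves $\omega$ and takes $a^\eps$ to $a^{-\eps}$. Since $\lambda_x^{-1}a^\eps=\alpha^\eps_x\circ a^\eps$, we have
\begin{equation}\label{hom}
(a^\eps\star_\eps b^\eps)(x)=\alpha^\eps_x(a\times_\hbar b).
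\end{equation}

\begin{prop}\label{limit}
The map $\hbar\mapsto a\times_\hbar b$ is smooth from $[0,\infty)$ to $A^\infty$, and
\[a\times_\hbar b=ab+\frac{i\hbar}2\{a,b\}+O(\hbar^2)\quad\mbox{in }A^\infty.\]
\end{prop}

\begin{proof}
Let $E$ be the Banach algebra of $C^k$-vectors of $\alpha$. Since $\Ad$ is polynomial, the norm of $\alpha_x$ on $E$ is $O((1+|x|)^m)$ for some $m$. So $a^\eps$ and $b^\eps$ lie in $\cB^m_\eps(E)$, with uniform bounds.

Let $I(\eps,u,v)\in E$ be the value at $0$ of the integrand in (\ref{prod}), for $f=a^\eps$ and $g=b^\eps$. It is smooth in $\eps$, and each $\partial_\eps^lI$ grows at most polynomially in $(u,v)$. The function $I$ itself decreases rapidly in $(u,v)$. On an interval of length one we have the Landau--Kolmogorov inequality
\[\sup\|\partial_\eps^lI\|^2\leq C\sup\|I\|\,\big(\sup\|I\|+\sup\|\partial_\eps^{2l}I\|\big).\]
Hence each $\partial^l_\eps I$ decreases rapidly, and $a\times_{\eps^2}b$ is a smooth $E$-valued function of $\eps$. Being even, it is a smooth function of $\eps^2$. This holds for every $k$.

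Write $a^\eps=a+\eps g_a^\eps$, where
\[g_a^\eps(x)=\int_0^1\alpha_{t\eps x}\Big(\sum x_jX_ja\Big)\,dt .\]
These functions vanish at $0$. They are uniformly bounded in $\cB^{m+1}_\eps(E)$, and they converge in $C^\infty(\h,E)$ to $\sum x_jX_ja$ as $\eps\to0$. Constants multiply pointwise, so
\[a\times_\hbar b=ab+\hbar\,(g_a^\eps\star_\eps g_b^\eps)(0).\]
By dominated convergence in (\ref{prod}), and by (\ref{moyal}), the coefficient of $\hbar$ tends to $\frac i2\{a,b\}$.
\end{proof}

By (\ref{hom}) and Propositions \ref{ext}, \ref{bdd} and \ref{limit}, $(A^\infty,\times_\hbar)$ is an associative $*$-algebra for the original involution, and $\|\cdot\|_\hbar$ is a \cstar-norm on it. We denote its completion by $A_\hbar$. For $\eps=0$ the function $a^\eps$ is constant, so $A_0=A$.

To relate $A_\hbar$ to a crossed product, consider the following operators on $L^2(\h,\cK)$:
\[(M(a)\Xi)(x)=\alpha^\eps_x(a)\Xi(x),\qquad(R_y\Xi)(x)=\sigma_\eps(xy^{-1},y)\,\Xi(xy^{-1}).\]
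The unitaries $V_y=R_y^*$ satisfy $V_yV_z=\overline{\sigma_\eps(y,z)}V_{yz}$ and $V_yM(a)V_y^*=M(\alpha^\eps_y(a))$. Thus $(M,V)$ is the regular representation of the twisted crossed product
\[B_\eps=A\rtimes_{\alpha^\eps,\bar\sigma_\eps}H_\eps .\]
It is faithful because $H_\eps$ is amenable. So $B_\eps$ is the closure of the set of operators
\[\rho_\eps(F)=\int R_yM(F(y))\,dy,\qquad F\in L^1(\h,A).\]
For $\psi\in\cS$, let $R_\psi=\int\check\psi(y)R_y\,dy$ be the operator $\Xi\mapsto\Xi*\check\psi$.

\begin{prop}\label{cross}
For $a\in A^\infty$ and $\psi\in\cS$ we have
\begin{equation}\label{LR}
L_{a^\eps}R_\psi=\rho_\eps\big((a^\eps\star\psi)\check{\ }\,\big),\qquad\|L_{a^\eps}R_\psi\|=\|a\|_\hbar\|R_\psi\|,
\end{equation}
and $B_\eps\cong A_\hbar\otimes\KK$.
\end{prop}

\begin{proof}
By a change of variables, $\rho_\eps(F)\Xi=\int U_w(\alpha^\eps_w\circ F)\,\Xi(w)\,dw$. On the other hand,
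\[f\star(U_w\star\psi)=U_w\star(\lambda_w^{-1}f\star\psi)\]
for Schwartz functions $f$, and hence for $f\in\cB_\eps(A)$. Take $f=a^\eps$, multiply by $\Xi(w)$ and integrate. Since $\lambda_w^{-1}a^\eps=\alpha_w^\eps\circ a^\eps$, this gives the first formula.

Identify $L^2(\h)$ with $\cH\otimes\overline\cH$ by means of $\pi$. The operators $R_\psi$ then form a dense subspace of $1\otimes\KK(\overline\cH)$, and $L_{a^\eps}$ commutes with them. So $L_{a^\eps}$ acts only on $\cK\otimes\cH$. This gives the second formula, and it shows that the closed span of the operators $L_{a^\eps}R_\psi$ is $A_\hbar\otimes\KK$.

It remains to show that the closed span $\mathcal V$ of the functions $a^\eps\star\psi$ is all of $\cS(\h,A)$. Given $a\in A^\infty$ and $\phi\in\cS$, let $b=\int\phi(y^{-1})\alpha^\eps_y(a)\,dy\in A^\infty$. Then $b^\eps=\int\alpha^\eps_w(a)\lambda_w\phi\,dw$, and so
\[b^\eps\star\psi=\int\alpha^\eps_w(a)\,(\lambda_w\phi\star\psi)\,dw .\]
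By Remark \ref{nil} we can choose $\phi,\psi,\vartheta\in\cS$ with
\[\Op(\phi)=|\xi\rangle\langle\eta|,\qquad\Op(\psi)=|\xi'\rangle\langle\eta'|,\qquad\Op(\vartheta)=|\xi\rangle\langle\eta'|,\]
for any four smooth vectors. Then $\lambda_w\phi\star\psi=c(w)\,U_w\star\vartheta$, where $c(w)=\Tr(\pi(w)^*|\xi'\rangle\langle\eta|)$. Here $c$ depends only on $(\xi',\eta)$, and $\vartheta$ only on $(\xi,\eta')$. By Remark \ref{nil} again, $\mathcal V$ contains
\[\int c(w)\,\alpha^\eps_w(a)\,(U_w\star\vartheta)\,dw\]
for all $c,\vartheta\in\cS$. Letting $c$ approach the point mass at $0$, we get $a\otimes\vartheta\in\mathcal V$. These elements span a dense subspace of $\cS(\h,A)$.
\end{proof}

\begin{thm}\label{udf}
Let $r\neq0$ be an $r$-matrix with nilpotent support $\h$, and let $\alpha$ be a strongly continuous action of $H$ on a \cstar-algebra $A$.
\begin{enumerate}
\item The products $\times_\hbar$ and the norms $\|\cdot\|_\hbar$ on $A^\infty$ form a strict deformation quantization of $A$ in the direction of $r$. That is, the \cstar-algebras $A_\hbar$ form a continuous field over $[0,\infty)$ in which the elements of $A^\infty$ are continuous sections, $A_0=A$, and
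\[\lim_{\hbar\to0}\Big\|\frac{a\times_\hbar b-ab}\hbar-\frac i2\{a,b\}\Big\|_\hbar=0 .\]
\item Every equivariant $*$-homomorphism $A\to B$ induces a $*$-homomorphism $A_\hbar\to B_\hbar$ that agrees with it on $A^\infty$.
\item For $\hbar>0$ we have $A_\hbar\otimes\KK\cong A\rtimes_{\alpha,\bar\sigma^\hbar}H$, and $K_*(A_\hbar)\cong K_*(A)$.
\end{enumerate}
\end{thm}

\begin{proof}
We first show that $\eps\mapsto\|\rho_\eps(F)\|$ is continuous for $F\in L^1(\h,A)$; the argument is the usual one (compare \cite{rcf}). The operators $\rho_\eps(F)$ depend strongly continuously on $\eps$, so their norms are lower semicontinuous.

Now let $\eps_n\to\eps$. Give $L^1(\h,A)$ the product and involution of $B_{\eps_n}$. For fixed arguments, these operations converge in $L^1$ to those of $B_\eps$. Hence $F\mapsto\limsup\|\rho_{\eps_n}(F)\|$ is a \cstar-seminorm for the operations of $B_\eps$, and it is dominated by the $L^1$-norm. It is therefore dominated by the universal norm, which is $\|\rho_\eps(F)\|$. This proves continuity.

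Fix a non-zero $\psi\in\cS$. By Proposition \ref{ext} and dominated convergence, $(a^\eps\star_\eps\psi)\check{\ }$ is a continuous function of $\eps$ with values in $L^1(\h,A)$. So the first norm in the second formula of (\ref{LR}) is continuous in $\eps$. The same holds for $\|R_\psi\|>0$, by the case $A=\CC$. Hence $\hbar\mapsto\|a\|_\hbar$ is continuous.

By Proposition \ref{bdd}, the norms $\|\cdot\|_\hbar$ are dominated, locally uniformly in $\hbar$, by a continuous seminorm on $A^\infty$. So $\|a_\hbar\|_\hbar$ is continuous for every continuous map $\hbar\mapsto a_\hbar\in A^\infty$. Together with Proposition \ref{limit}, this proves (1).

An equivariant homomorphism preserves $\times_\hbar$, and it is contractive for $\|\cdot\|_\hbar$ by (\ref{LR}). This proves (2). It also shows that the norms do not depend on the faithful representation of $A$.

The first part of (3) is Proposition \ref{cross}, transported by $x\mapsto\eps x$. Let $(\pi_\hbar,\cH_\hbar)$ be the irreducible $\sigma^\hbar$-representation of $H$. Then
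\begin{equation}\label{untwist}
(A\rtimes_{\alpha,\bar\sigma^\hbar}H)\otimes\KK(\cH_\hbar)\cong(A\otimes\KK(\cH_\hbar))\rtimes_{\alpha\otimes\Ad\pi_\hbar}H .
\end{equation}
The right side is obtained from $A\otimes\KK(\cH_\hbar)$ by an even number of successive crossed products by $\RR$. So Connes' Thom isomorphism (\cite{con}) gives the second part.
\end{proof}

\section{Morita equivalence for quantum nilmanifolds.}

Let $G$ be nilpotent, let $r\neq0$ be an $r$-matrix on $\g$, and let $H\subset G$ be the closed subgroup given by its support. For a closed subgroup $\Gamma\subset G$, the group $H$ acts on $\Gamma\backslash G$ by right translations. Theorem \ref{udf} gives a strict deformation quantization $C_0(\Gamma\backslash G)_\hbar$ of the Poisson structure induced by $r$, defined on an algebra that contains $C_c^\infty(\Gamma\backslash G)$. All Poisson structures that come from left-invariant ones on $G$ arise in this way. When $\Gamma$ is a lattice, we call the unital algebra $C(\Gamma\backslash G)_\hbar$ a {\em quantum nilmanifold}.

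\begin{nota}
We denote by $\Ind_H^G\KK(\cH_\hbar)$ the \cstar-algebra of continuous functions $T:G\to\KK(\cH_\hbar)$ such that $T(gh)=\pi_\hbar(h)^*T(g)\pi_\hbar(h)$ for $h\in H$, and such that $\|T(\cdot)\|\in C_0(G/H)$. The group $G$ acts on it by left translations.
\end{nota}

\begin{thm}\label{green}
Let $\hbar>0$. There is a $G$-equivariant isomorphism $C_0(G)_\hbar\cong\Ind_H^G\KK(\cH_\hbar)$. For every closed subgroup $\Gamma$ of $G$, the \cstar-algebras
\[C_0(\Gamma\backslash G)_\hbar\quad\mbox{and}\quad C_0(G)_\hbar\rtimes\Gamma\]
are Morita equivalent. In particular, if $r$ is non-degenerate on $\g$, then $C_0(\Gamma\backslash G)_\hbar$ is Morita equivalent to the twisted group algebra $C^*(\Gamma,\bar\sigma^\hbar)$.
\end{thm}

\begin{proof}
Let $\Op_\hbar$ be the Weyl correspondence of $(H,\omega/\hbar)$. For $a\in C_c^\infty(G)$ set
\[T_a(g)=\Op_\hbar\big(h\mapsto a(gh)\big).\]
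By Proposition \ref{weyl}, $T_a\in\Ind_H^G\KK(\cH_\hbar)$. Represent $C_0(G)$ by the direct sum of the point evaluations. Then $L_{a^\eps}$ is a multiple of $\bigoplus_gT_a(g)$, so $a\mapsto T_a$ is isometric for $\|\cdot\|_\hbar$ and extends to a $*$-homomorphism on the closure of $C_c^\infty(G)$. That closure is $C_0(G)_\hbar$, because a dense invariant subspace of smooth vectors is dense in the Fr\'echet space of all smooth vectors. The functions $T_a$ form a module over $C_c^\infty(G/H)$, and their values at each point are dense in $\KK(\cH_\hbar)$. So the homomorphism is onto. It is clearly equivariant.

By Theorem \ref{udf} and (\ref{untwist}), $C_0(\Gamma\backslash G)_\hbar$ is Morita equivalent to $C_0(\Gamma\backslash G,\KK(\cH_\hbar))\rtimes H$. The left action of $\Gamma$ and the right action of $H$ on $G$ are free and proper, and they commute. Let $\Gamma$ act trivially on $\KK(\cH_\hbar)$, and let $H$ act by $\Ad\pi_\hbar$. Raeburn's symmetric imprimitivity theorem (\cite{rae}) then says that the last crossed product is Morita equivalent to $(\Ind_H^G\KK(\cH_\hbar))\rtimes\Gamma$. When $H=G$, this algebra is $\KK(\cH_\hbar)\rtimes_{\Ad\pi_\hbar}\Gamma\cong\KK(\cH_\hbar)\otimes C^*(\Gamma,\bar\sigma^\hbar)$.
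\end{proof}

\begin{rk}\label{qhm}
Let $G$ be the three-dimensional Heisenberg group, and let $X_0$ span the center of $\g$. The two-dimensional subalgebras of $\g$ are the planes containing $X_0$. So the $r$-matrices are the elements $V\wedge X_0$, for $V\in\g/\RR X_0\cong\RR^2$, and all of them are fixed by $\Ad G$. Since $H$ is abelian, $\times_\hbar$ is Rieffel's product.

The center of $G$ acts on a Heisenberg manifold through a circle. On its spectral subspaces of degrees $m$ and $n$ the product is
\[a\times_\hbar b=\alpha_{-ntV}(a)\,\alpha_{mtV}(b),\]
where $t$ is a fixed multiple of $\hbar$. Thus the fixed-point algebra is $C(\TT^2)$, and the first spectral subspace is the module of sections of a line bundle, with one of its two actions twisted by a translation. This is the description of $D^c_{\mu\nu}$ given in \cite{aee} and used in \cite{ab}, with $(\mu,\nu)$ proportional to $\hbar V$ (see also \cite{ae}).
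\end{rk}

\begin{rk}
For $G=\RR^2$, the last assertion of Theorem \ref{green} is the Morita equivalence between the rotation algebras with parameters $\vartheta$ and $1/\vartheta$. For non-abelian $G$ and non-degenerate $r$, the bracket on the nilmanifold $\Gamma\backslash G$ does not come from any action of $\RR^d$. Indeed, such an action would have open orbits, so it would be transitive and $\Gamma\backslash G$ would be a torus.
\end{rk}

\section{Galois objects for exponential Lie groups.}

All von Neumann algebras in this section have separable predual, and $\Ind$ denotes induction of actions on von Neumann algebras.

\begin{defi}
A {\em $G$-Galois object} is a von Neumann algebra $N$ with an ergodic, integrable action of $G$ such that $N\rtimes G$ is a factor. A {\em dual unitary 2-cocycle} is a unitary $\Omega\in W^*(G)\bar\otimes W^*(G)$ such that
\[(\Omega\otimes1)(\hat\Delta\otimes\iota)(\Omega)=(1\otimes\Omega)(\iota\otimes\hat\Delta)(\Omega),\]
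where $\hat\Delta(\lambda_g)=\lambda_g\otimes\lambda_g$. It is {\em cohomologous} to $(u\otimes u)\Omega\hat\Delta(u)^*$, for any unitary $u\in W^*(G)$.
\end{defi}

We use the following facts from \cite{dc} and \cite[Section 2]{bgnt1}. For a Galois object, $N\rtimes G\cong B(L^2(N))$ is a type I factor. Each dual unitary 2-cocycle defines a Galois object, and two cocycles define isomorphic Galois objects if and only if they are cohomologous. A Galois object comes from a cocycle if and only if the canonical representation of $G$ on $L^2(N)$ is equivalent to the regular representation.

We also use Takesaki's imprimitivity theorem (\cite[Section X.4]{tak}). An equivariant unital embedding of $L^\infty(G/S)$ into the center of $N$ identifies $N$ with $\Ind_S^GN_0$, for an essentially unique $S$-algebra $N_0$, and
\begin{equation}\label{imp}
N\rtimes G\cong(N_0\rtimes S)\bar\otimes B(L^2(G/S)).
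\end{equation}
Finally, recall that a connected Lie subgroup of a simply connected solvable Lie group is closed and simply connected, and that the corresponding homogeneous space is diffeomorphic to a Euclidean space.

\begin{prop}\label{conn}
Let $L=W\rtimes G$, where $W$ is a vector group and $G$ is solvable. Let $T$ be a closed subgroup of $L$. If $G$ has a simply connected open orbit in $L/T$, then $T$ is connected.
\end{prop}

\begin{proof}
Let $T_0$ be the identity component of $T$, and consider the covering $L/T_0\to L/T$. The preimage of the given orbit is a disjoint union of copies of it, indexed by $T/T_0$. Each of them is an open $G$-orbit.

The group $WT_0$ equals $W\rtimes S_1$ for a connected subgroup $S_1$ of $G$. Since $T_0/(W\cap T_0)\cong S_1$ is simply connected, $W\cap T_0$ is a linear subspace of $W$. The $G$-space $L/T_0$ fibers over $G/S_1$, and its fiber is the affine space $W/(W\cap T_0)$, on which $S_1$ acts by affine maps. The open $G$-orbits correspond to the open $S_1$-orbits in this fiber. These are the components of the complement of a real algebraic set, so there are finitely many of them.

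Thus $T/T_0$ is a finite group. It acts freely on $L/T_0$, which is a Euclidean space. By Smith theory it is trivial.
\end{proof}

\begin{prop}\label{mackey}
Let $G$ be solvable, and let it act on a von Neumann algebra $N$. If $N\rtimes G$ is a type I factor, then $N\cong\Ind_H^GB(\cH)$ for a connected closed subgroup $H$ of $G$ and a projective representation of $H$ on a Hilbert space $\cH$.
\end{prop}

\begin{proof}
By the imprimitivity theorem, it suffices to show that $N$ is of type I and that its center is equivariantly isomorphic to $L^\infty(G/H)$ with $H$ connected. We argue by induction on $\dim G$, the case of the trivial group being clear.

Let $C$ be the last non-trivial term of the derived series of $G$. It is a normal vector subgroup. Set $M=N\rtimes C$ and $W=\widehat C$. The group $G$ acts on $M$, through its given action on $N$ and by conjugation on $C$. Together with the dual action, this gives an action of $L=W\rtimes G$ on $M$.

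The algebra $N\rtimes G$ is a twisted crossed product of $M$ by $G/C$. After tensoring with $B(\ell^2)$, the twisted action is exterior equivalent to an action (\cite{sut}), and this does not change the action on the center. So the induction hypothesis shows that $M$ is of type I, and that its center is $L^\infty(G/S)$ for a connected closed subgroup $S$.

Consider a point realization of the action of $L$ on the center of $M$. It has a conull $G$-orbit, isomorphic to $G/S$. Hence it has a conull $L$-orbit $L/T$, in which this $G$-orbit is open. Since $G/S$ is simply connected, $T$ is connected by Proposition \ref{conn}. As in the proof of that proposition, $WT=W\rtimes S_1$ with $S_1$ connected, and $W\cap T$ is a linear subspace of $W$. Moreover $M\cong\Ind_T^LB(\cK)$ for some Hilbert space $\cK$.

The $W$-invariant part of the center of $M$ is $L^\infty(L/WT)=L^\infty(G/S_1)$. It lies in the fixed-point algebra $M^W=N$. Being central in $M$, it is central in $N$ and fixed by $C$. Thus $C\subset S_1$ and $N\cong\Ind_{S_1}^GN_0$ for some $S_1$-algebra $N_0$.

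Decompose $N$ and $M$ over $G/S_1$, so that $M_y=N_y\rtimes C$ for almost every $y$. As a $W$-algebra, $M_y$ is induced from an action on $B(\cK)$ of a conjugate $W_y$ of $W\cap T$. By Takesaki duality and (\ref{imp}),
\begin{align*}
N_y\bar\otimes B(L^2(C))&\cong M_y\rtimes W\\
&\cong W^*(W_y,c_y)\bar\otimes B(\cK)\bar\otimes B(L^2(W/W_y)),
\end{align*}
for a multiplier $c_y$ on the vector group $W_y$. On the centers, these isomorphisms take the action of $C$ on $N_y$ to the dual action of $C=\widehat W$.

The multiplier $c_y$ is cohomologous to the exponential of an alternating bilinear form. Let $W'_y\subset W_y$ be the radical of this form. By the Stone--von Neumann theorem, $W^*(W_y,c_y)$ is of type I with center $L^\infty(\widehat{W'_y})$. The group $C$ acts on this center by translations, through the restriction map $\widehat W\to\widehat{W'_y}$. That map is a linear surjection.

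Each $N_y$ is isomorphic to $N_0$, with the action of $C$ changed by an automorphism of $C$. We conclude that $N_0$ is of type I, and that its center is $L^\infty(C/C_0)$ as a $C$-algebra, for a linear subspace $C_0$.

In particular, the action of $S_1$ on the center of $N_0$ is essentially transitive. So this center is $L^\infty(S_1/H)$ for a closed subgroup $H$, and $C$ has a conull orbit in $S_1/H$. Since $C$ is normal, $S_1$ permutes the $C$-orbits transitively. They are therefore all conull, and there is only one. Hence $S_1/H\cong C/C_0$ is simply connected, and $H$ is connected. Thus $N$ is of type I, with center $L^\infty(G/H)$.
\end{proof}

\begin{nota}
Let $G$ be exponential, and let $r$ be a unimodular $r$-matrix on $\g$. Let $H\subset G$ be the subgroup given by its support, and let $(\pi,\cH)$ be the projective representation of Proposition \ref{flat}. We set $N_r=\Ind_H^GB(\cH)$. In particular, $N_0=L^\infty(G)$.
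\end{nota}

\begin{thm}\label{main}
Let $G$ be an exponential Lie group. The map $r\mapsto N_r$ induces a bijection from the set of $\Ad G$-orbits of unimodular $r$-matrices on $\g$ onto the set of isomorphism classes of $G$-Galois objects. Every $G$-Galois object comes from a dual unitary 2-cocycle, so the same orbits classify these cocycles up to cohomology. In particular:
\begin{enumerate}
\item If $G$ is nilpotent, the cohomology classes correspond to the orbits of all $r$-matrices. Every Galois object other than $L^\infty(G)$ is the weak closure of one of the algebras $C_0(G)_\hbar$ of Theorem \ref{green}.
\item If $G$ is the three-dimensional Heisenberg group, the cohomology classes are parametrized by $\RR^2$, that is, by the parameters $(\mu,\nu)$ of the quantum Heisenberg manifolds.
\item Every dual unitary 2-cocycle on the connected $ax+b$ group is cohomologous to $1$.
\end{enumerate}
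\end{thm}

\begin{proof}
For any $\sigma$-representation $(\pi,\cH)$ of a closed subgroup $H$, the fixed-point algebra of $N=\Ind_H^GB(\cH)$ is the commutant $\pi(H)'$. By (\ref{imp}),
\begin{equation}\label{fac}
N\rtimes G\cong W^*(H,\bar\sigma)\bar\otimes B(\cH)\bar\otimes B(L^2(G/H)).
\end{equation}

Let $r$ be unimodular. Then $N_r$ is ergodic, and $N_r\rtimes G$ is a factor by Proposition \ref{flat}. To see that the action is integrable, take a rank-one projection $e$ on $\cH$ and a non-zero $k\in C_c(G)^+$. The function
\[g\mapsto\int_Hk(gh)\,\pi(h)e\,\pi(h)^*\,dh\]
is a non-zero positive element of $N_r$. The integral of its translates over $G$ is a multiple of $\int_H\pi(h)e\,\pi(h)^*\,dh$, which is bounded because $\pi$ is square-integrable. For an ergodic action, the existence of one such element implies integrability. So $N_r$ is a Galois object.

The representation of $G$ on $L^2(N_r)$ is induced from that of $H$ on the Hilbert--Schmidt operators on $\cH$. By Proposition \ref{weyl}, the latter is the regular representation of $H$. So the former is the regular representation of $G$, and $N_r$ comes from a dual unitary 2-cocycle.

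Conversely, let $N$ be a Galois object. By Proposition \ref{mackey}, $N\cong\Ind_H^GB(\cH)$ with $H$ connected, and hence exponential. We may assume that the multiplier of the projective representation is the one defined by a 2-cocycle $\omega$ on $\h$. By (\ref{fac}), $W^*(H,\bar\sigma)$ is a factor. Proposition \ref{flat} shows that $H$ is unimodular and that $\omega$ is non-degenerate. So $\omega$ is the inverse of a unimodular $r$-matrix $r$. The representation is irreducible because $N$ is ergodic, and therefore $N\cong N_r$.

Conjugate $r$-matrices clearly give isomorphic Galois objects. Suppose now that $N_r\cong N_{r'}$. Comparing centers, we get an isomorphism of $G$-spaces $G/H\cong G/H'$. After replacing $r'$ by a conjugate, we may assume that $H=H'$ and that this isomorphism is the identity. The inducing actions of $H$ are then isomorphic, so their multipliers are cohomologous. Hence $\omega'=\omega_\xi$ for some $\xi\in\h^*$. By Proposition \ref{flat}, $\xi=w\cdot0$ for some $w\in H$, and (\ref{equiv}) gives $r'=\Ad_wr$.

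Nilpotent Lie algebras are unimodular, and $\Ind_H^G\KK(\cH)$ is weakly dense in $N_r$. So (1) follows from Theorem \ref{green}, and (2) follows from Remark \ref{qhm}. The only non-zero subalgebra of even dimension of the Lie algebra of the $ax+b$ group is the whole algebra, which is not unimodular. This proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} Abadie, B. {\em Morita equivalence for quantum Heisenberg manifolds.} Proc. Amer. Math. Soc. 133 (2005); arXiv:math/0503466.

\bibitem{aee} Abadie, B.; Eilers, S.; Exel, R. {\em Morita equivalence for crossed products by Hilbert \cstar-bimodules.} Trans. Amer. Math. Soc. 350 (1998).

\bibitem{ae} Abadie, B.; Exel, R. {\em Deformation quantization via Fell bundles.} Math. Scand. 89 (2001).

\bibitem{bc} Baues, O.; Cort\'es, V. {\em Symplectic Lie groups.} Ast\'erisque 379 (2016).

\bibitem{bb} Belti\c t\u a, I.; Belti\c t\u a, D. {\em Boundedness for Weyl--Pedersen calculus on flat coadjoint orbits.} Int. Math. Res. Not. (2015).

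\bibitem{ber} Bernat, P., et al. {\em Repr\'esentations des groupes de Lie r\'esolubles.} Dunod, Paris, 1972.

\bibitem{bg} Bieliavsky, P.; Gayral, V. {\em Deformation quantization for actions of K\"ahlerian Lie groups.} Mem. Amer. Math. Soc. 236 (2015).

\bibitem{bgnt1} Bieliavsky, P.; Gayral, V.; Neshveyev, S.; Tuset, L. {\em Quantization of subgroups of the affine group.} J. Funct. Anal. 280 (2021).

\bibitem{bgnt2} Bieliavsky, P.; Gayral, V.; Neshveyev, S.; Tuset, L. {\em Quantization of locally compact groups associated with essentially bijective 1-cocycles.} Internat. J. Math. 35 (2024).

\bibitem{bh} Borel, A.; Haefliger, A. {\em La classe d'homologie fondamentale d'un espace analytique.} Bull. Soc. Math. France 89 (1961).

\bibitem{con} Connes, A. {\em An analogue of the Thom isomorphism for crossed products of a \cstar-algebra by an action of $\RR$.} Adv. Math. 39 (1981).

\bibitem{dc} De Commer, K. {\em Galois objects and cocycle twisting for locally compact quantum groups.} J. Operator Theory 66 (2011).

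\bibitem{dr} Drinfeld, V. G. {\em On constant, quasiclassical solutions of the Yang--Baxter quantum equation.} Soviet Math. Dokl. 28 (1983).

\bibitem{ehw} Esposito, C.; Heins, M.; Waldmann, S. {\em Convergent twist deformations.} arXiv:2602.16593.

\bibitem{eg} Etingof, P.; Gelaki, S. {\em On cotriangular Hopf algebras.} Amer. J. Math. 123 (2001).

\bibitem{fu} Fujiwara, H. {\em Repr\'esentations monomiales des groupes de Lie r\'esolubles exponentiels.} In: The orbit method in representation theory, Progr. Math. 82, Birkh\"auser, 1990.

\bibitem{how} Howe, R. {\em On a connection between nilpotent groups and oscillatory integrals associated to singularities.} Pacific J. Math. 73 (1977).

\bibitem{lm} Lichnerowicz, A.; Medina, A. {\em On Lie groups with left-invariant symplectic or K\"ahlerian structures.} Lett. Math. Phys. 16 (1988).

\bibitem{nt} Neshveyev, S.; Tuset, L. {\em Deformation of \cstar-algebras by cocycles on locally compact quantum groups.} Adv. Math. 254 (2014).

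\bibitem{ped} Pedersen, N. V. {\em Matrix coefficients and a Weyl correspondence for nilpotent Lie groups.} Invent. Math. 118 (1994).

\bibitem{rae} Raeburn, I. {\em Induced \cstar-algebras and a symmetric imprimitivity theorem.} Math. Ann. 280 (1988).

\bibitem{rcf} Rieffel, M. A. {\em Continuous fields of \cstar-algebras coming from group cocycles and actions.} Math. Ann. 283 (1989).

\bibitem{rhm} Rieffel, M. A. {\em Deformation quantization of Heisenberg manifolds.} Comm. Math. Phys. 122 (1989).

\bibitem{rlie} Rieffel, M. A. {\em Lie group convolution algebras as deformation quantizations of linear Poisson structures.} Amer. J. Math. 112 (1990).

\bibitem{rmem} Rieffel, M. A. {\em Deformation quantization for actions of $\RR^d$.} Mem. Amer. Math. Soc. 106 (1993).

\bibitem{rq} Rieffel, M. A. {\em Questions on quantization.} Contemp. Math. 228 (1998); arXiv:quant-ph/9712009.

\bibitem{sut} Sutherland, C. E. {\em Cohomology and extensions of von Neumann algebras, II.} Publ. Res. Inst. Math. Sci. 16 (1980).

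\bibitem{tak} Takesaki, M. {\em Theory of operator algebras II.} Springer, 2003.

\end{thebibliography}

\end{document}
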